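\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newdefinition{rem}{Remark}
\newdefinition{defi}{Definition}

\begin{document}

\begin{frontmatter}

\title{Classification of the integrable $n$ body and $n$ centre problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the meromorphically integrable Hamiltonians whose potential is a finite sum of inverse distances, in any dimension and with arbitrary nonzero coefficients. They are the orthogonal sums of one dimensional problems, central force problems and Euler two centre problems. It follows that the $n$ body problem with positive masses is integrable on an invariant vector space only if all its motions are homographic. We also determine the integrable Coulomb systems, and we prove that the $n$ body problem with $n\geq3$ is not integrable for any nonzero complex masses. The proofs use no central configuration. They rest on an integrability condition for the monodromy at high energy.
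\end{abstract}

\end{frontmatter}

\section{Introduction}

This article deals with the Hamiltonians
\begin{equation}\label{eqH}
H=\frac12\,p\cdot p+V(q),\qquad V=\sum_{k=1}^s\frac{a_k}{r_k},\qquad r_k^2=Q_k(q),
\end{equation}
on a Euclidean space $E$ of dimension $N$. The $a_k$ are nonzero complex numbers. The $Q_k$ are real polynomials of degree $2$, nonnegative on $E$, and no two of them are proportional. The $n$ body problem has this form once the masses are absorbed in the Euclidean structure. So do its restrictions to invariant vector spaces (colinear, isosceles, rhomboidal, dihedral problems), the anisotropic Kepler problem, the problem of fixed centres, and the classical models of atoms and molecules.

The study of their integrability goes back to Bruns and Poincar\'e \cite{Bruns,Poincare}; see also \cite{Julliard}. The theories of Ziglin \cite{Ziglin} and of Morales, Ramis and Sim\'o \cite{MRS} led to proofs of meromorphic non integrability for three bodies and for some other cases \cite{Boucher,Tsygvintsev,MS}. Combot \cite{Combot} treated the planar $n$ body problem and the colinear $3$ and $4$ body problems for all positive masses. Maciejewski, Przybylska and Combot \cite{MPC} then treated the planar problem on the levels of energy and angular momentum. Other members of the class \eqref{eqH} have been studied one by one, for instance the isosceles problem \cite{NP}, anisotropic potentials \cite{AER} and fixed centres \cite{Bolotin,KT,Shibayama}.

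In \cite{Combot}, Combot suggests that the $n$ body problem should be non integrable even in its particular cases. He also observes that orthogonal sums of Kepler problems are integrable, and finds invariant vector spaces on which the $n$ body problem reduces to such a sum. His non homographic examples all contain a negative mass. This raises two questions: are there other integrable cases, and is the negative mass necessary? The usual method is ill suited to them, since it needs a central configuration and information on the Hessian there.

We first fix the meaning of integrability, following \cite{CombotAlg}.

\begin{defi}
We call $Q_k$ \emph{linear} if it is the square of a real affine function, and we then take this function for $r_k$. Otherwise we call $Q_k$ \emph{branched}. Let $\mathcal S$ be the covering of $\{q\in E_{\mathbb C}:\prod Q_k(q)\neq0\}$ on which the branched $r_k$ are single valued. We say that $H$ is \emph{integrable} if it has $N$ independent first integrals in involution which are meromorphic on $\mathcal S\times E_{\mathbb C}$.
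\end{defi}

A branched $Q_k$ is squarefree and has no complex factor in common with another $Q_l$, so $\mathcal S$ is connected. Nothing is assumed on the behaviour of the integrals at collisions or at infinity. The main results are the following.

\begin{thm}\label{thm1}
The Hamiltonian \eqref{eqH} is integrable if and only if there is an orthogonal decomposition $E=E_0\oplus E_1\oplus\dots\oplus E_m$ with the following properties. Each $Q_k$ depends only on the component $x$ of $q$ in one of the spaces $E_1,\dots,E_m$, and for each $j\geq1$ one of these cases holds:
\begin{itemize}
\item[(a)] $\dim E_j=1$;
\item[(b)] the $Q_k$ attached to $E_j$ are proportional to $|x-c|^2+d_k^2$, with a common centre $c$;
\item[(c)] exactly two $Q_k$ are attached to $E_j$, and they are proportional to $|x-c_1|^2$ and $|x-c_2|^2$.
\end{itemize}
\end{thm}

In particular, the answer does not depend on the values of the $a_k$. For the $n$ body problem, we call a vector space of configurations \emph{invariant} if it is not contained in the collision set and contains the accelerations of its collision free elements.

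\begin{thm}\label{thm2}
Let $E$ be an invariant vector space of the $n$ body problem in $\mathbb R^d$, with the centre of mass at the origin.
\begin{itemize}
\item Suppose that the masses are real and nonzero, and that the kinetic energy is positive definite on $E$. Then the restricted problem is integrable if and only if $V|_E=\sum_j a_j/|\pi_jq|$ for orthogonal projections $\pi_j$ with mutually orthogonal ranges.
\item Suppose that the masses are positive. Then the restricted problem is integrable if and only if all nonzero configurations of $E$ are similar. They are then central, and all motions in $E$ are homographic.
\end{itemize}
\end{thm}

\begin{cor}\label{cor1}
Consider $n\geq1$ moving particles of positive masses and $n'$ fixed particles in $\mathbb R^d$, $d\geq2$, all with nonzero charges. This Coulomb system is integrable if and only if $n=1$ and $n'\leq2$, or $n=2$ and $n'=0$.
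\end{cor}

\begin{thm}\label{thm3}
For $n\geq3$, $d\geq1$ and any nonzero complex numbers $m_i$, $a_{ij}$, the Hamiltonian
$$\sum_{i=1}^n\frac{p_i^2}{2m_i}+\sum_{i<j}\frac{a_{ij}}{|q_i-q_j|},\qquad q_i\in\mathbb R^d,$$
is not integrable.
\end{thm}

The first part of Theorem \ref{thm2} says that Combot's mechanism is the only one, and the second that a negative mass is necessary. These results concern complete integrability in the complex domain. We do not determine all the first integrals of the non integrable systems.

At high energy the orbits are almost straight lines, and following them along closed paths in complex time gives maps close to the identity. Expansions at high velocity are already the basis of the proof of Bruns. Integrals over complex paths are a known obstruction to the integrability of perturbed systems \cite{Kozlov,Yagasaki}, when the first integrals depend analytically or meromorphically on the small parameter. Here they may have an essential singularity at infinite energy. We overcome this with the convergence of iterated commutators, an idea of Zassenhaus which Ghys \cite{Ghys} applied to analytic diffeomorphisms. The result is the integrability condition of Theorem \ref{thmtame}. We then test it on functions which involve very few terms of the potential.

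\section{Monodromy at high energy}

In this section and the next one, the dot may be any nondegenerate complex symmetric bilinear form, and gradients refer to it. Momenta are identified with velocities. We write $Q_k^0$ for the quadratic part of $Q_k$, and we call its rank the rank of $Q_k$.

\subsection{Melnikov functions}

Put $H_\varepsilon=\frac12p\cdot p+\varepsilon V$. If $H$ is integrable, rescaling $p$ shows that $H_\varepsilon$ is integrable for every $\varepsilon\neq0$. For $\varepsilon=0$ the motions are $q=b+tv$. We use $(b,v)$ as coordinates on the phase space, with
$$\{f,g\}=\nabla_bf\cdot\nabla_vg-\nabla_vf\cdot\nabla_bg .$$

Fix a generic base point $(b_0,v_0)$. The polynomials $Q_k(b_0+tv_0)$ have degree $2$, do not vanish at $t=0$, and have no common zeros. The branched ones have simple zeros. The line therefore lifts to a connected curve $\Gamma\subset\mathcal S$. It is a Galois covering of the punctured $t$ plane, whose group $G$ changes the signs of the branched $r_k$. Let $\chi_k$ be the character by which $G$ acts on $r_k$. It is trivial when $Q_k$ is linear.

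Let $\gamma$ be a closed path in $\Gamma$ starting at the base point. The flow of $H_\varepsilon$ along $\gamma$ is a symplectic map $\Phi_\gamma$. It is holomorphic in $(\varepsilon,b,v)$ near $(0,b_0,v_0)$, and it is the identity for $\varepsilon=0$. It preserves every meromorphic first integral of $H_\varepsilon$. Products of paths correspond to compositions of maps.

\begin{defi}
A germ $W$ at $(b_0,v_0)$ is a \emph{Melnikov function} if, for some $\gamma$ and some $n\geq1$,
$$f\circ\Phi_\gamma=f+\varepsilon^n\{f,W\}+O(\varepsilon^{n+1})\qquad\hbox{for all }f.$$
We denote by $\mathfrak g$ the complex span of the Melnikov functions.
\end{defi}

The commutator of two paths gives, up to sign, the Poisson bracket of their Melnikov functions. So $\mathfrak g$ is a Lie algebra.

The computations are simple because $\nabla(a_k/r_k)$ has a single valued primitive $Y_k(t)$ along $\Gamma$. Suppose first that $Q_k$ is branched. The map $y\mapsto r_k^3\frac{d}{dt}(y/r_k)$ is an injective endomorphism of the space of affine functions of $t$. So there is a unique primitive $Y_k$ such that $r_kY_k$ is affine in $t$, and
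\begin{equation}\label{eqY1}
r_kY_k=a_k\nabla Q_k/\dot Q_k\qquad\hbox{at the zeros of }Q_k,
\end{equation}
where $\dot Q_k$ is the derivative in $t$. If $Q_k=x^2+d^2$ has rank one, with $x$ affine, we have
\begin{equation}\label{eqY2}
Y_k=\frac{a_k\nabla x}{x(v)\,r_k},
\end{equation}
where $x(v)$ is the linear part of $x$ evaluated at $v$. We also take \eqref{eqY2} as the definition of $Y_k$ when $Q_k$ is linear. In all cases $G$ acts on $Y_k$ by $\chi_k$. Put $Y=\sum Y_k$.

\begin{lem}\label{lemMagnus}
As a formal series in $\varepsilon$, $\Phi_\gamma$ is the time one map of a Hamiltonian $\varepsilon W^{(1)}+\varepsilon^2W^{(2)}+\cdots$, where
$$W^{(1)}=\oint_\gamma V\,dt,\qquad W^{(2)}=\frac12\oint_\gamma Y\cdot Y\,dt+Y(0)\cdot\nabla_vW^{(1)}.$$
\end{lem}

\begin{proof}
Under the change of variables $q=b+tv$, $p=v$, the Hamiltonian becomes $\varepsilon V_t$, with $V_t=V(b+tv)$. The first two terms of the Magnus expansion are $W^{(1)}$ and
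$$\frac12\oint dt\int_0^t\{V_t,V_{t'}\}\,dt',\qquad\hbox{where }\{V_t,V_{t'}\}=(t'-t)\,\nabla V(t)\cdot\nabla V(t').$$
Put $\tilde Y=Y-Y(0)$, which vanishes at both ends of $\gamma$. The inner integral equals $-\nabla V(t)\cdot\int_0^t\tilde Y$. An integration by parts gives $W^{(2)}=\frac12\oint\tilde Y\cdot\tilde Y\,dt$. Finally, $\nabla_vW^{(1)}=\oint t\,\nabla V\,dt=-\oint Y\,dt$.
\end{proof}

Let $\gamma_k$ be a lift to $\Gamma$ of the boundary of a Jordan domain which contains the zeros of $Q_k$ and no zero of another $Q_l$. It is a closed path.

\begin{lem}\label{lemlist}
The following functions belong to $\mathfrak g$:
\begin{itemize}
\item[(i)] $W_k=Q_k^0(v)^{-1/2}$, for every $k$;
\item[(ii)] $T_k=\nabla Q_k\cdot\nabla Q_k/\dot Q_k^3$, evaluated at a zero of $Q_k(b+tv)$, for $Q_k$ branched;
\item[(iii)] $T_{kl}=\oint_\gamma Y_k\cdot Y_l\,dt$, for $k\neq l$ and $Q_l$ branched, where $\gamma=\gamma_k$, or else $Q_k$ is branched too and $\gamma$ is any closed path.
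\end{itemize}
\end{lem}

\begin{proof}
For (i), the path $\gamma_k$ gives $W^{(1)}=\pm2\pi i\,a_kW_k$.

For (ii), go twice around a zero of $Q_k$. Terms which are odd in $r_k$ integrate to zero, and so do terms which do not involve $Q_k$. Thus $W^{(1)}=0$ and $W^{(2)}=\frac12\oint Y_k\cdot Y_k\,dt$. By \eqref{eqY1}, the residue of the integrand is $a_k^2T_k$.

For (iii), put $\chi=\chi_k\chi_l$. Take a closed path in the homology class $\sum_{g\in G}\chi(g)\,g\gamma$. Only the terms of $V$ and of $Y\cdot Y$ with character $\chi$ contribute to the integrals of Lemma \ref{lemMagnus}. If $Q_k$ is branched, the only such term is $2Y_k\cdot Y_l$. If $Q_k$ is linear, the other such terms are holomorphic inside $\gamma_k$. In both cases $W^{(1)}=0$ and $W^{(2)}=|G|\,T_{kl}$.
\end{proof}

These functions involve only $Q_k$ and $Q_l$. They can be continued analytically without regard to the other terms of the potential. For $\gamma=\gamma_k$, an integration by parts gives
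\begin{equation}\label{eqparts}
T_{kl}=-\oint_{\gamma_k}\nabla(a_k/r_k)\cdot Z_l\,dt,
\end{equation}
where $Z_l$ is a primitive of $Y_l$ inside $\gamma_k$. So $T_{kl}$ remains holomorphic when the two zeros of $Q_k$ merge.

\subsection{The integrability condition}

\begin{defi}
For a vector space $\mathcal W_0$ of germs, let $\mathcal W_{j+1}$ be the span of $\{\mathcal W_j,\mathcal W_j\}$. A family of germs is \emph{tame} if, for every finite dimensional subspace $\mathcal W_0$ of the Lie algebra it generates, $\mathcal W_j=0$ for some $j$. Otherwise it is \emph{wild}.
\end{defi}

\begin{thm}\label{thmtame}
If $H$ is integrable, then $\mathfrak g$ is tame.
\end{thm}

\begin{proof}
We may assume that $\mathcal W_0$ is spanned by the Melnikov functions of a finite set of paths, closed under inversion. Let $\Sigma_0$ be the set of the corresponding maps, and $\Sigma_{j+1}$ the set of commutators of two elements of $\Sigma_j$.

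Suppose that $f$, $g$ and their inverses are within $\delta$ of the identity on a ball of radius $\rho$, and that $8\delta<\tau<\rho$. We have
$$fgf^{-1}g^{-1}-\mathrm{id}=(fg-gf)\circ f^{-1}g^{-1}.$$
By the Cauchy estimates, the commutator is defined on the ball of radius $\rho-\tau$ and is within $C\delta^2/\tau$ of the identity there, with $C$ depending only on $N$. Apply this repeatedly, with $\tau_j=2^{-j}\tau_0$ and $\delta_j=4^{-j}\delta_0$, where $\delta_0/\tau_0$ is small. We obtain $\varepsilon_0>0$ and a ball $B$ around $(b_0,v_0)$ with the following property: the elements of all the $\Sigma_j$ are holomorphic on $\{|\varepsilon|<\varepsilon_0\}\times B$, and they tend uniformly to the identity as $j\to\infty$.

Fix $\varepsilon$ with $0<|\varepsilon|<\varepsilon_0$. Choose a point of $B$ where the commuting integrals $F_1,\dots,F_N$ of $H_\varepsilon$ are holomorphic and independent. Near it there are coordinates $(F,\theta)$ in which their Hamiltonian vector fields are the $\partial/\partial\theta_i$. Our maps preserve the $F_i$ and these vector fields. For $j$ large, the elements of $\Sigma_j$ send a smaller neighbourhood of the point into this chart. So they have the form $(F,\theta)\mapsto(F,\theta+h(F))$ there, and they commute. By analyticity, all the elements of $\Sigma_{j+1}$ are the identity on $B$ for this value of $\varepsilon$.

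The integer $j$ depends on $\varepsilon$, but some $j$ works for uncountably many values of $\varepsilon$. It then works for all $\varepsilon$, by analyticity. Taking leading terms in $\varepsilon$, we see that $\mathcal W_{j+1}$ consists of constants. Hence $\mathcal W_{j+2}=0$.
\end{proof}

\begin{rem}
The proof only uses commuting vector fields which span the tangent spaces to the levels of the first integrals. So Theorem \ref{thmtame}, and all our non integrability statements, also hold for meromorphic integrability in the extended sense of Bogoyavlenskij \cite{Bogo}.
\end{rem}

\section{Wild families}

\subsection{Reductions}

Tameness is expressed by the vanishing of iterated brackets. So it is preserved by analytic continuation, and by the two following operations.

\emph{Passing to the limit.} Suppose that the $f_i$ form a tame family and that $\lambda^{n_i}f_i(\lambda b,v)$ converges locally uniformly as $\lambda\to\infty$. Then the limits form a tame family, because each iterated bracket of the limits is the limit of the corresponding rescaled bracket. This lets us replace $Q_k$ and $Q_l$ by their quadratic parts in $T_k$ and, using \eqref{eqparts}, in $T_{kl}$ for $\gamma=\gamma_k$.

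\emph{Restricting.} Suppose that the reflection in a subspace $E'$ preserves the polynomials $Q_k$ involved in a tame family. Near a point of the phase space of $E'$, the functions of Lemma \ref{lemlist} are invariant under this reflection. Their Hamiltonian vector fields are then tangent to the phase space of $E'$. So restriction commutes with brackets, and the restricted family is tame.

\subsection{Leading terms along a hypersurface}

Let $\Delta$ be holomorphic near a point $z$, with $\Delta(z)=0$ and $d\Delta(z)\neq0$. Put $Df=\{f,\Delta\}$. The orbit of $D$ through $z$ lies in $\Delta=0$, and we call it the \emph{characteristic}. We consider finite sums of terms $h\,\Delta^\alpha(\log\Delta)^n$, with $h$ holomorphic, $\alpha\in\frac12\mathbb Z$ and $n\in\mathbb N$. Writing dots for terms with a larger $\alpha$, we have
\begin{equation}\label{eqlead}
\{A\Delta^{-i}+\cdots,\,B\Delta^{-j}+\cdots\}=(iA\,DB-jB\,DA)\,\Delta^{-i-j-1}+\cdots
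\end{equation}
We say that $A\Delta^{-i}+\cdots$ has \emph{type} $(m,i)$ if $A$ vanishes at $z$ to order exactly $m$ along the characteristic. By \eqref{eqlead}, the bracket of functions of types $(m,i)$ and $(m',i')$ has type $(m+m'-1,\,i+i'+1)$, provided that $im'\neq i'm$.

\begin{lem}\label{lemtypes}
Consider three functions of types $(m+n\mu,\,i+n\nu)$, $n=0,1,2$, with $\mu,\nu\geq0$, and put $\delta=i\mu-m\nu$. If $\delta>0$, or if $\delta=-\mu-\nu\neq0$, they form a wild family.
\end{lem}

\begin{proof}
For the functions numbered $n$ and $n'$, the nonvanishing condition reads $(n'-n)\delta\neq0$. So the three brackets have types in arithmetic progression, with the same difference $(\mu,\nu)$ and with first term $(2m-1+\mu,\,2i+1+\nu)$. The new value of $\delta$ is $2\delta+\mu+\nu$, which satisfies the same hypothesis. By induction, no $\mathcal W_j$ vanishes.
\end{proof}

\begin{lem}\label{lemzero}
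Let $f$ have type $(0,i)$ with $i>0$. Let $W$ be holomorphic at $z$, and suppose that $DW$ has a zero of finite order $\mu\geq1$ at $z$ along the characteristic. Then $f,W$ form a wild family.
\end{lem}

\begin{proof}
By \eqref{eqlead}, the functions $f$, $\{f,W\}$ and $\{\{f,W\},W\}$ have types $(n\mu,i+n)$, $n=0,1,2$. Lemma \ref{lemtypes} applies with $\delta=i\mu$.
\end{proof}

We shall mostly use the hypersurface of lines meeting a subspace $x=y=0$ of codimension $2$. Here $x,y$ are independent linear forms, and
\begin{equation}\label{eqDelta}
\Delta=x(b)\,y(v)-y(b)\,x(v).
\end{equation}
On functions of $v$, $D$ is the derivation along $x(v)\nabla y-y(v)\nabla x$.

\begin{lem}\label{lemforms}
Let $x'$ be either $x$ or a linear form independent of $x,y$. Let $y'$ be either $y$ or a linear form independent of $x,y$. Assume that $x'$ and $y'$ are not proportional, and that
$$\nabla x\cdot\nabla y\neq0,\qquad\nabla x\cdot\nabla x'\neq0.$$
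Suppose that along an open part of $\Delta=0$, a function $f$ has leading term $A\Delta^{-i}$ with $i>0$, or $A\log\Delta$, where $A$ is not identically zero on $\Delta=0$. Then $f$, $W=(x(v)x'(v))^{-1/2}$ and $\tilde W=(y(v)y'(v))^{-1/2}$ form a wild family.
\end{lem}

\begin{proof}
All the linear forms in this proof are evaluated at $v$. The form
$$Dx'=(\nabla y\cdot\nabla x')\,x-(\nabla x\cdot\nabla x')\,y$$
does not vanish identically on $x'=0$. The form $Dy=(\nabla y\cdot\nabla y)\,x-(\nabla x\cdot\nabla y)\,y$ is not zero, and $Dy'$ is a combination of $x$ and $y$. Hence $D(yy')\neq0$, that is, $D\tilde W\neq0$.

At a generic point of $x'=0$, the function $\tilde W$ is holomorphic while $DW$ is infinite. So $\vartheta=DW/D\tilde W$ is infinite along a hypersurface transverse to $D$. It follows that $D\vartheta$ is not identically zero.

Choose a point $z$ of $\Delta=0$ at which $A$, $D\tilde W$ and $D\vartheta$ are finite and nonzero. Then $D(W-\vartheta(z)\tilde W)$ has a simple zero at $z$ along the characteristic. In the logarithmic case, $\{f,\tilde W\}$ has type $(0,1)$. In the other case, $f$ has type $(0,i)$. We conclude by Lemma \ref{lemzero}.
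\end{proof}

\subsection{Two coupled terms}

\begin{lem}\label{lemlog}
Suppose that $Q_k=xx'$ and $Q_l=yy'$, where the linear forms satisfy the hypotheses of Lemma \ref{lemforms} with $x'\neq x$ and $y'\neq y$. Then $W_k$, $W_l$ and $T_{kl}$, taken along $\gamma_k$, form a wild family.
\end{lem}

\begin{proof}
Let $t_x$ and $t_y$ be the zeros of $x$ and $y$ on the line. At a generic point of $\Delta=0$ they coincide, and $x'$, $y'$ do not vanish at $t_x$. Near $t_x$ we have
$$Y_k\cdot Y_l=\frac{h(t)}{\sqrt{(t-t_x)(t-t_y)}}$$
with $h$ holomorphic. By \eqref{eqY1}, on $\Delta=0$ the value $h(t_x)$ is a nonzero multiple of $\nabla x\cdot\nabla y$. Now $T_{kl}$ is twice the integral between the two zeros of $Q_k$, one of which is $t_x$. Hence $T_{kl}=A\log\Delta+A'$, with $A,A'$ holomorphic and $A\neq0$. Lemma \ref{lemforms} applies.
\end{proof}

For two linear terms, Lemma \ref{lemlist} gives only the commuting functions $W_k$, and we have to go to order $3$.

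\begin{lem}\label{lemthird}
Suppose that $Q_k=x^2$ and $Q_l=y^2$ are linear, with $\nabla x$, $\nabla y$ independent, $\nabla x\cdot\nabla y\neq0$ and $\nabla x\cdot\nabla x\neq0$. Suppose also that each $Q_m$ either has rank one or has its gradient everywhere orthogonal to $\nabla x$ and $\nabla y$. Then $\mathfrak g$ is wild.
\end{lem}

\begin{proof}
Put the origin in the subspace $Z=\{x=y=0\}$. Let $W_k^{(1)},W_k^{(2)}$ and $W_l^{(1)},W_l^{(2)}$ be the functions of Lemma \ref{lemMagnus} for $\gamma_k$ and $\gamma_l$. The first order terms are nonzero multiples of $1/x(v)$ and $1/y(v)$, so they commute. The commutator of the two paths therefore has order $\varepsilon^3$, and
$$f=\{W_k^{(1)},W_l^{(2)}\}+\{W_k^{(2)},W_l^{(1)}\}\in\mathfrak g.$$

We compute the pole of $f$ along the hypersurface \eqref{eqDelta}. By \eqref{eqY2},
$$\frac12\oint_{\gamma_k}Y\cdot Y\,dt=\frac{2\pi i\,a_k}{x(v)^2}\sum_{m\neq k}\nabla x\cdot Y_m(t_x).$$
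Only the terms of rank one contribute. At a generic point of $\Delta=0$, such a term is holomorphic unless $Q_m$ vanishes on $Z$. In that case $r_m=x_m=\alpha_mx+\beta_my$, and $x_m(t_x)=-\beta_m\Delta/x(v)$. The term containing $Y(0)$ is holomorphic. So, up to holomorphic functions, $W_k^{(2)}=P_k/\Delta$ and likewise $W_l^{(2)}=P_l/\Delta$, where
$$P_k=-\frac{2\pi i\,a_k}{x(v)}\sum_{m\neq k}\frac{a_m\nabla x\cdot\nabla x_m}{\beta_m\,x_m(v)},\qquad
P_l=\frac{2\pi i\,a_l}{y(v)}\sum_{m\neq l}\frac{a_m\nabla y\cdot\nabla x_m}{\alpha_m\,x_m(v)},$$
and the sums run over the $Q_m$ vanishing on $Z$. By \eqref{eqlead},
$$f=\big(P_k\,DW_l^{(1)}-P_l\,DW_k^{(1)}\big)\Delta^{-2}+\cdots$$

Consider the poles of this coefficient along $x(v)=0$. The function $P_l$ has a simple pole, coming from $m=k$. The function $DW_k^{(1)}$ has a double pole, because $\nabla x\cdot\nabla x\neq0$. The product $P_k\,DW_l^{(1)}$ has at most a simple pole. So the coefficient has a triple pole and is not zero. Lemma \ref{lemforms} applies with $x'=x$ and $y'=y$.
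\end{proof}

\section{The quadratic parts}

From now on, until the end of the proof of Theorem \ref{thm1}, the space $E$ is Euclidean and we assume that $H$ is integrable. By Theorem \ref{thmtame}, $\mathfrak g$ is tame for every generic base point. We write
$$Q_k=M_k(q-c_k)\cdot(q-c_k)+d_k^2,$$
with $M_k\neq0$ symmetric and positive semidefinite.

\subsection{Anisotropic terms}

\begin{prop}\label{prop1}
Each $M_k$ is a multiple of an orthogonal projection.
\end{prop}

\begin{proof}
Suppose that $M_k$ has two distinct nonzero eigenvalues $\alpha,\beta$. Pass to the limit, and restrict $W_k$ and $T_k$ to the plane of two corresponding eigenvectors. There $Q_k=ww'$ with $w,w'=\sqrt\alpha\,q_1\pm i\sqrt\beta\,q_2$. Put $L=b_1v_2-b_2v_1$. At the zero of $w$ on the line, we have $w'=2i\sqrt{\alpha\beta}\,L/w(v)$. Since $\nabla w\cdot\nabla w=\alpha-\beta$, we get
$$T_k=\frac{\alpha-\beta}{2i\sqrt{\alpha\beta}\;w(v)^2\,L}.$$
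Take $\Delta=L$, so that $D$ rotates $v$. Then
$$DW_k=(\alpha-\beta)\,v_1v_2\,(\alpha v_1^2+\beta v_2^2)^{-3/2}.$$
At a point with $L=0$ and $v=(1,0)$, $T_k$ has type $(0,1)$ and $DW_k$ has a simple zero along the characteristic. By Lemma \ref{lemzero} the family is wild, a contradiction.
\end{proof}

After rescaling the $Q_k$ and the $a_k$, we may thus assume that $M_k=\pi_k$ is an orthogonal projection.

\subsection{Terms of rank at least two}

\begin{prop}\label{prop2}
If $\pi_l$ has rank at least $2$, then for every $k$ either $\pi_k=\pi_l$ or $\pi_k\pi_l=0$.
\end{prop}

\begin{proof}
Suppose not. Passing to the limit, we may assume that $Q_k=|\pi_kq|^2$ and $Q_l=|\pi_lq|^2$. By the classical normal form of two projections (see \cite{Halmos}), $E$ is an orthogonal sum of lines and planes which are invariant under $\pi_k$ and $\pi_l$, and on which both have rank at most one. Call such a block \emph{coupled} if $\pi_k\pi_l\neq0$ on it. On a coupled block the two ranges are spanned by unit vectors with scalar product $\kappa\in\,]0,1]$. There is at least one coupled block.

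\emph{First case: the range of $\pi_l$ contains a line killed by $\pi_k$.} Restrict to the sum of this line and of a coupled block. There
$$Q_k=x^2,\qquad Q_l=y_1^2+y_2^2,\qquad\nabla x\cdot\nabla y_1=\kappa,\qquad\nabla x\cdot\nabla y_2=0.$$
Put $L=y_1(b)y_2(v)-y_2(b)y_1(v)$. Differentiation shows that $Y_l=a_l(y_1\nabla y_2-y_2\nabla y_1)/(Lr_l)$. Taking the residue in \eqref{eqparts}, we find that $T_{kl}$ is a nonzero multiple of
$$\frac{1}{x(v)^2L}\cdot\frac{y_2}{r_l}\Big|_{t=t_x}.$$

If $\kappa=1$, then $x=y_1$ and this function equals $\pm1/(y_1(v)^2L)$. With $\Delta=L$, we have $DW_k=\pm y_2(v)/y_1(v)^2$, which has a simple zero along the characteristic at $y_2(v)=0$. Lemma \ref{lemzero} gives a contradiction.

If $\kappa<1$, the forms $x$, $y=y_1+iy_2$ and $y'=y_1-iy_2$ are independent. With $\Delta$ as in \eqref{eqDelta}, we have $y(t_x)=-\Delta/x(v)$. At a generic point of $\Delta=0$, the quantities $L$, $y'(t_x)$ and $y_2(t_x)$ are nonzero. So $T_{kl}=A\Delta^{-1/2}$ with $A$ holomorphic and nonzero. Lemma \ref{lemforms} with $x'=x$ gives a contradiction.

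\emph{Second case: the range of $\pi_k$ contains a line killed by $\pi_l$.} Since there is also a coupled block, $\pi_k$ has rank at least $2$. We apply the first case with $k$ and $l$ exchanged.

\emph{Third case: every block on which $\pi_k$ or $\pi_l$ is nonzero is coupled.} There are then at least two coupled blocks, and one of them has $\kappa<1$ because $\pi_k\neq\pi_l$. Restrict to the sum of two blocks with $\kappa_1<1$ and $\kappa_2\leq1$. There $Q_k=x_1^2+x_2^2$ and $Q_l=y_1^2+y_2^2$, with $\nabla x_j\cdot\nabla y_j=\kappa_j$. Put
$$x=x_1+ix_2,\qquad x'=x_1-ix_2,\qquad y=y_1-iy_2,\qquad y'=y_1+iy_2.$$
The independence hypotheses of Lemma \ref{lemlog} hold because $x_1$ and $y_1$ are independent. Moreover $\nabla x\cdot\nabla y=\kappa_1+\kappa_2$ and $\nabla x\cdot\nabla x'=2$. So Lemma \ref{lemlog} gives a contradiction.
\end{proof}

\subsection{Terms of rank one}

\begin{prop}\label{prop3}
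If $\pi_k$ and $\pi_l$ have rank one, then either $\pi_k=\pi_l$ or $\pi_k\pi_l=0$.
\end{prop}

\begin{proof}
Suppose not. If $Q_k$ and $Q_l$ are both linear, Proposition \ref{prop2} shows that the hypotheses of Lemma \ref{lemthird} hold, and this is a contradiction.

Otherwise we may assume that $Q_l$ is branched. Write $Q_k^0=x^2$ and $Q_l^0=y^2$, and take $T_{kl}$ along $\gamma_k$. By \eqref{eqY2}, its limit is a nonzero multiple of $\nabla x\cdot\nabla y/(x(v)y(v)\Delta)$. Lemma \ref{lemforms} with $x'=x$ and $y'=y$ gives a contradiction.
\end{proof}

\section{The problem of fixed centres}

By Propositions \ref{prop1}, \ref{prop2} and \ref{prop3}, the distinct ranges $E_1,\dots,E_m$ of the $\pi_k$ are mutually orthogonal. The terms attached to $E_j$ have the form
$$Q_k=|x-c_k|^2+d_k^2,\qquad x,c_k\in E_j.$$
It remains to study these terms when $\dim E_j\geq2$. Any three centres lie in a plane of $E_j$, and the reflection in this plane preserves the corresponding $Q_k$. So we may restrict to the plane.

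\subsection{Expansion far from the centres}

Write $v=we_1$, where $(e_1,e_2)$ is a direct orthonormal frame. For a point $c$ of the plane, let $\rho_c=(b-c)\cdot e_2$ be the signed distance from $c$ to the line, and put $\rho_k=\rho_{c_k}$. We expand for large $\rho_c$, and we write $\rho$ for any of these distances in the error terms. Put $h_k=(\rho_k^2+d_k^2)^{1/2}$, with $h_k\sim\rho_k$.

At a zero of $Q_k$ we have $\nabla Q_k\cdot\nabla Q_k=-4d_k^2$ and $\dot Q_k=\pm2iwh_k$. So, up to a nonzero constant factor,
\begin{equation}\label{eqTk}
T_k=w^{-3}\big(d_k^2\rho_k^{-3}+O(\rho^{-5})\big).
\end{equation}

\begin{lem}\label{lemcentres}
Let $c$ be the midpoint of $c_k$ and $c_l$. For a suitable path, and up to a nonzero constant factor,
$$T_{kl}=w^{-3}\Big(d_k^2\rho_k^{-3}+d_l^2\rho_l^{-3}-\tfrac12|c_k-c_l|^2\rho_c^{-3}+O(\rho^{-5})\Big).$$
\end{lem}

\begin{proof}
Put the origin at $c$, and write $\rho=\rho_c$ and $c_k=-c_l=\xi e_1+\eta e_2$. Let $\sigma=x\cdot e_1$ be the coordinate along the line, and put $\sigma_k=\sigma-\xi$, $\sigma_l=\sigma+\xi$. Then $r_k^2=\sigma_k^2+h_k^2$ and
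$$Y_k=\frac{a_k}{wr_k}\Big(e_1-\frac{\sigma_k\rho_k}{h_k^2}\,e_2\Big).$$
So $T_{kl}$ is a constant multiple of
$$w^{-3}\oint\big(1+\theta(\sigma^2-\xi^2)\big)\frac{d\sigma}{r_kr_l},\qquad\theta=\frac{\rho_k\rho_l}{h_k^2h_l^2}=\rho^{-2}+O(\rho^{-4}).$$

We take a path which goes twice around the zeros $\xi+ih_k$ and $-\xi+ih_l$. Put $h=(h_k+h_l)/2$ and $u=\sigma-ih$. The two zeros are then $u=\pm u_0$, with $u_0$ bounded, and
$$r_k^2r_l^2=(u^2-u_0^2)\big((2ih+u)^2-u_1^2\big),$$
with $u_1$ bounded and independent of $u$. The numerator equals
$$1-\theta(h^2+\xi^2)+\theta\,u\,(2ih+u),$$
and $1-\theta(h^2+\xi^2)=O(\rho^{-2})$. Odd powers of $u$ integrate to zero against $du/\sqrt{u^2-u_0^2}$. Expanding the other factor of $1/(r_kr_l)$ in powers of $1/h$, we find that the integral is a nonzero constant times
$$h^{-1}\big(1-\theta(h^2+\xi^2)+O(\rho^{-4})\big).$$
Now $h=\rho+O(\rho^{-1})$ and $h^2=h_kh_l+(h_k-h_l)^2/4$. Since $\rho_k=\rho-\eta$ and $\rho_l=\rho+\eta$, we have
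$$\theta h_kh_l=1-\frac{d_k^2}{2\rho_k^2}-\frac{d_l^2}{2\rho_l^2}+O(\rho^{-4}),\qquad
h_k-h_l=-2\eta+\frac{d_k^2-d_l^2}{2\rho}+O(\rho^{-2}).$$
Twice the expression above is therefore
$$\big(d_k^2+d_l^2-2\xi^2-2\eta^2\big)\rho^{-3}+3\eta\,(d_k^2-d_l^2)\,\rho^{-4}+O(\rho^{-5}).$$
This is the stated formula, because $|c_k-c_l|^2=4(\xi^2+\eta^2)$.
\end{proof}

\subsection{End of the classification}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that $H$ is integrable and that some $E_j$ falls under none of (a), (b), (c). Then $\dim E_j\geq2$, and one of the following holds:
\begin{itemize}
\item there are $k,l$ with $c_k\neq c_l$ and $d_k\neq0$;
\item all the $d_k$ attached to $E_j$ vanish, and there are three distinct centres $c_1,c_2,c_3$.
\end{itemize}
By \eqref{eqTk} and Lemma \ref{lemcentres}, the restriction of $\mathfrak g$ to a plane through these centres contains functions
$$f_c=w^{-3}\big(\rho_c^{-3}+O(\rho^{-5})\big)$$
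for two distinct points $c=c',c''$. In the first case these points are $c_k$ and the midpoint of $c_k,c_l$. In the second case they are the midpoints of $c_1,c_2$ and of $c_1,c_3$.

Put $L=b_1v_2-b_2v_1$. Up to nonzero constants, the limits of $f_{c'}$ and $f_{c'}-f_{c''}$ are
$$f=L^{-3},\qquad g=\ell(v)L^{-4},$$
where $\ell(v)=w\,(c'-c'')\cdot e_2$ is a nonzero real linear form in $v$. Take $\Delta=L$, so that $D^2\ell=-\ell$. Bracketing $g$ with $f$ twice, and then twice more, gives nonzero multiples of $\ell L^{-12}$ and $\ell L^{-20}$. At a real point with $L=0$, $\ell(v)=0$ and $v\neq0$, these three functions have types $(1,4)$, $(1,12)$ and $(1,20)$. Lemma \ref{lemtypes} applies with $\mu=0$, $\nu=8$ and $\delta=-8$. So the family is wild, a contradiction.

Conversely, under the conditions of the theorem, $H$ is a sum of Hamiltonians on the spaces $E_j$, and it suffices to integrate each of them. On $E_0$ the motion is free. In case (a) the energy is enough. In case (b) we add the squared angular momenta about $c$ in a flag of subspaces of dimensions $2,\dots,\dim E_j$. In case (c) we use such a flag in the orthogonal complement of the axis, together with the energy and the integral given by separation in elliptic coordinates \cite{Whittaker}. All these integrals are rational in $q$, $p$ and the $r_k$.
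\end{proof}

\section{Integrable $n$ body problems}

\subsection{Invariant vector spaces}

\begin{proof}[Proof of Theorem \ref{thm2}]
The restricted problem has the form \eqref{eqH}, once we collect the mutual distances which are proportional on $E$ and drop the terms which cancel. When some distances have rank one on $E$, we fix their signs on a connected component of the collision free set. All the $Q_k$ are homogeneous. So case (c) of Theorem \ref{thm1} does not occur, and in cases (a) and (b) there is a single term, with $Q_k$ proportional to $|x|^2$. This proves the first statement.

Suppose now that the masses are positive and that the problem is integrable. No term cancels. So each mutual distance $r_{ij}$ is a nonzero multiple of the norm of the component of $q$ in one of the spaces of Theorem \ref{thm1}. Suppose that $r_{12}$ is attached to $E_1$ and $r_{13}$ to $E_2$. For $q\in E_1\setminus\{0\}$ we have $r_{13}=0$, so $r_{23}=r_{12}\neq0$, and $r_{23}$ is attached to $E_1$. In the same way it is attached to $E_2$, which is absurd. Hence two distances with a common body are attached to the same space. It follows that all the $r_{ij}$ are proportional, that is, all nonzero configurations of $E$ are similar.

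Conversely, suppose that all the $r_{ij}$ are proportional on $E$. With the centre of mass at the origin,
$$\sum_{i<j}m_im_jr_{ij}^2=\Big(\sum_im_i\Big)\sum_im_i|q_i|^2.$$
So $V|_E$ is a Kepler potential for the kinetic metric, and it is integrable. As $E$ is invariant, the acceleration of $q\in E$ is given by the gradient of $V|_E$, which is parallel to $q$. So $q$ is central, and the motions are homographic.
\end{proof}

\subsection{Coulomb systems}

\begin{proof}[Proof of Corollary \ref{cor1}]
Suppose that $n\geq2$ and $n+n'\geq3$. Consider the squared distances from the first moving particle to the second one and to a third particle. Their quadratic parts have rank $d\geq2$. They are not proportional, and their ranges are not orthogonal. So the system is not integrable by Theorem \ref{thm1}. For $n=1$, Theorem \ref{thm1} allows exactly $n'\leq2$. For $n=2$ and $n'=0$ we have the two body problem.
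\end{proof}

\subsection{Complex masses}

\begin{proof}[Proof of Theorem \ref{thm3}]
The kinetic form is nondegenerate, so Sections 2 and 3 apply. The sums $m_1+m_2$, $m_1+m_3$ and $m_2+m_3$ cannot all vanish, and we may assume that $m_1+m_2\neq0$. Let $Q_k$ and $Q_l$ be the squared distances from the first body to the second and to the third.

If $d=1$, put $x=q_1-q_2$ and $y=q_1-q_3$. All the terms are linear, and
$$\nabla x\cdot\nabla y=\frac1{m_1}\neq0,\qquad\nabla x\cdot\nabla x=\frac1{m_1}+\frac1{m_2}\neq0.$$
So $\mathfrak g$ is wild by Lemma \ref{lemthird}.

If $d\geq2$, restrict $W_k$, $W_l$ and $T_{kl}$ to the planar problem. Put $z_j=q_{j,1}+iq_{j,2}$ and $z_j'=q_{j,1}-iq_{j,2}$, and take
$$x=z_1-z_2,\qquad x'=z_1'-z_2',\qquad y=z_1'-z_3',\qquad y'=z_1-z_3.$$
These four forms are independent, and $Q_k=xx'$, $Q_l=yy'$. Moreover $\nabla x\cdot\nabla y=2/m_1$ and $\nabla x\cdot\nabla x'=2/m_1+2/m_2$ are nonzero. So $\mathfrak g$ is wild by Lemma \ref{lemlog}.

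In both cases, Theorem \ref{thmtame} shows that the Hamiltonian is not integrable.
\end{proof}

\end{document}
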